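\documentclass[11pt,reqno]{amsart}

\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,amsthm}
\usepackage{hyperref}

\newcounter{n}
\numberwithin{n}{section}
\theoremstyle{plain}
\newtheorem{lemma}[n]{Lemma}
\newtheorem{theorem}[n]{Theorem}
\newtheorem{corollary}[n]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[n]{Definition}

\renewcommand\phi\varphi
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\LL{\mathbb L}
\newcommand\calE{\mathcal E}
\newcommand\Var{\operatorname{Var}}
\newcommand\curv{\operatorname{curv}}

\title[A Mermin--Wagner theorem for discrete symmetries]{A Mermin--Wagner theorem for discrete symmetries\\and delocalisation without planarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A two-dimensional system cannot break a continuous symmetry.
Since the 1970s, the same has been predicted for a discrete symmetry, provided that twisting it by one step costs little energy.
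Existing proofs require the interaction to have a special form.
Our first main result establishes the prediction for every finite-range interaction whose second differences along the symmetry are uniformly small.
It applies, for example, to $\Z_q$-symmetric spin models with arbitrary smooth interactions at all inverse temperatures up to order $q^2$.
Our second main result is that integer-valued height functions with bounded second differences delocalise logarithmically at high temperature, for every boundary condition.
The interaction need not be planar, convex, even, pairwise, or shift-invariant, and the heights may be vectors.
Both results follow from a third: conditionally on an auxiliary field, the symmetry variable of any such system is exactly a planar ferromagnet, namely the discrete Gaussian model in an external field.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background on symmetry breaking in two dimensions}

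The Mermin--Wagner theorem~\cite{MW66} owes much of its importance to the fact that it ignores the details of the interaction.
In the form due to Dobrushin and Shlosman~\cite{DS75} and Pfister~\cite{Pfi81}, it says that a continuous symmetry of a smooth short-range interaction on $\Z^2$ is shared by all Gibbs measures.
Ioffe, Shlosman, and Velenik~\cite{ISV02} weakened smoothness to continuity.
The counterpart for real-valued surfaces, that the height variance grows at least logarithmically, holds in similar generality~\cite{BLL75,ISV02,MP15}.
All these proofs twist the configuration by an amount that varies slowly in space.

A discrete symmetry cannot be twisted slowly, and at low temperature it is often broken.
Renormalisation group arguments nevertheless predict that it behaves like a continuous symmetry as soon as a single step is cheap.
Three instances of this prediction are well known.
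\begin{itemize}
\item Spins on the circle whose symmetry is reduced to $\Z_q$ should not order unless the inverse temperature is at least of order $q^2$~\cite{JKKN77,EPS79}.
\item An integer-valued surface, whose symmetry is the vertical shift, should be rough at high temperature.
\item A two-dimensional crystal on a substrate of sufficiently short period should float rather than lock~\cite{NH79}.
\end{itemize}
The details of the interaction should again be irrelevant.
The aim of this article is to prove this.

\subsection{Height functions and earlier results}

Most rigorous work concerns the second instance.
The results closest to ours are the following.
\begin{enumerate}
\item Fr\"ohlich and Spencer~\cite{FS81} treated the nearest-neighbour discrete Gaussian, solid-on-solid, and clock models by a multiscale expansion; see also~\cite{KP17,Wir19}.
Garban and Sep\'ulveda~\cite{GS24} extended the Gaussian result to arbitrarily shifted heights.
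Ott and Schweiger~\cite{OS25} covered the potentials $|\nabla\phi|^p$ with $0<p\leq2$ at any tilt.
\item Lammers~\cite{Lam22a} and Lammers and Ott~\cite{LO24} found proofs based on planar percolation, building on Sheffield~\cite{She05}.
These need a planar graph and a convex pair potential.
The method was developed further in~\cite{AHPS21,vEL23,Lam22b,GL25}.
It is noted in~\cite{LO24} that non-planar models without special combinatorial structure had remained out of reach.
\item Bauerschmidt, Park, and Rodriguez~\cite{BPR24} identified the scaling limit of finite-range discrete Gaussian models at high temperature by renormalisation.
\item Dario, van Engelenburg, and Garban~\cite{DEG26} recently proved delocalisation on periodic two-dimensional graphs for the \emph{annealed Gaussian} pair potentials of~\cite{AHPS21}.
Their Boltzmann weights are mixtures of centred Gaussians, and the potentials need not be convex.
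\end{enumerate}
Each of these results uses a rigid property of the interaction: an explicit analytic form, monotonicity together with planarity, or a representation by centred Gaussians.
Such properties can be destroyed by an arbitrarily small perturbation.
For instance, none of the results covers the solid-on-solid model with a weak antiferromagnetic coupling along the diagonals.

\subsection{An informal description of the main results}

We measure the cost of a step by the \emph{curvature} of the interaction, that is, the supremum of its second differences along the symmetry.
We show that if the curvature is below a constant depending only on the range, then every Gibbs measure is symmetric (Theorem~\ref{thm:symmetry}).
If the symmetry shifts a height, then the variance of this height grows at least logarithmically, uniformly in the boundary condition, and there is no Gibbs measure at all (Theorem~\ref{thm:deloc}).

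The strategy has a parallel in Lammers and Ott~\cite{LO24}.
They observe that conditionally on $|\phi|$, the variable on which the reflection symmetry acts, namely the sign of $\phi$, is a ferromagnet, so that classical correlation inequalities become available.
They also remove asymmetries of the potential by passing to two replicas.
Our third main result (Theorem~\ref{thm:hidden}) says that a similar conditional ferromagnet always exists for the shift symmetry.
Conditionally on a suitable auxiliary field, the symmetry variable is the nearest-neighbour discrete Gaussian model on $\Z^2$, at any prescribed temperature, in an external field.
Everything that is non-planar, non-convex, or inhomogeneous is absorbed in that field.
The two-replica inequality of Regev and Stephens-Davidowitz~\cite{RSD17} then removes the field, and what remains is a planar model for which delocalisation is known.

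Mixtures of centred Gaussians have been used before in this subject~\cite{BK07,AHPS21,DEG26}.
The new ingredient here is Lemma~\ref{lem:mixture}.
It shows that on a lattice, once the centres are allowed to move, \emph{every} weight of small curvature is an exact positive mixture of Gaussians with one common covariance.
This is a discrete phenomenon: on $\R^n$, such a mixture is necessarily real-analytic.

Our hypothesis excludes hard constraints and potentials of superquadratic growth, and we prove nothing about those.

\subsection{Organisation of the article}

Section~\ref{sec:main} gives the definitions and the precise statements.
Section~\ref{sec:background} collects what we need about the discrete Gaussian model.
Section~\ref{sec:hidden} constructs the conditional ferromagnet.
Sections~\ref{sec:deloc} and~\ref{sec:symmetry} deduce delocalisation and the absence of symmetry breaking respectively.

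\section{Main results}\label{sec:main}

\subsection{Spin systems with a discrete symmetry}

Fix a range $R\geq1$.
Write $B_x:=x+\{0,\dots,R\}^2$ for $x\in\Z^2$, and $\Lambda_L:=\{-L,\dots,L\}^2$ for $L\geq0$.

\begin{definition}[spins, twists]
Each $x\in\Z^2$ carries a standard Borel space $E_x$, a nonzero $\sigma$-finite measure $\lambda_x$, and a bimeasurable bijection $\tau_x:E_x\to E_x$ preserving $\lambda_x$.
Let $\Omega:=\prod_xE_x$.
For $s:\Z^2\to\Z$ and $\omega\in\Omega$, the \emph{twisted configuration} is given by $(\tau^s\omega)_x:=\tau_x^{s_x}\omega_x$.
We write $\tau$ for the twist by the constant function $1$, and $e_y$ for the indicator function of the site $y$.
\end{definition}

\begin{definition}[potentials, curvature]
A \emph{potential} is a family $\Phi=(\Phi_x)_{x\in\Z^2}$ of measurable functions $\Omega\to\R$, such that $\Phi_x$ depends only on the spins in $B_x$ and $\Phi_x\circ\tau=\Phi_x$.
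Its \emph{curvature} is
\[
\curv(\Phi):=\sup_{x,y,z,\omega}\left|\Phi_x(\tau^{e_y+e_z}\omega)-\Phi_x(\tau^{e_y}\omega)-\Phi_x(\tau^{e_z}\omega)+\Phi_x(\omega)\right|,
\]
where $y=z$ is allowed.
\end{definition}

The inverse temperature is included in $\Phi$.
Neither the spin spaces nor the potential have to be shift-invariant.
Single-site terms that respect the symmetry are part of $\lambda_x$ and may be arbitrarily strong.

\begin{definition}[specifications, Gibbs measures]
For finite $\Lambda\subset\Z^2$, let $H_\Lambda:=\sum_{x:B_x\cap\Lambda\neq\varnothing}\Phi_x$ and
\[
\gamma_\Lambda(\cdot,\psi):=\frac1{Z_\Lambda(\psi)}e^{-H_\Lambda}\Big(\delta_{\psi|_{\Z^2\smallsetminus\Lambda}}\times\prod_{x\in\Lambda}\lambda_x\Big).
\]
The boundary condition $\psi\in\Omega$ is \emph{admissible} for $\Lambda$ if the normalising constant $Z_\Lambda(\psi)$ is finite.
A probability measure $\mu$ on $\Omega$ is a \emph{Gibbs measure} if, for each finite $\Lambda$, almost every $\psi$ is admissible and $\mu=\mu\gamma_\Lambda$.
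\end{definition}

\begin{definition}[heights]
A \emph{height} is a measurable function $\eta:E_0\to\R$ such that $\eta\circ\tau_0=\eta+1$.
We regard it as a function on $\Omega$.
\end{definition}

\begin{definition}[the discrete Gaussian model in a field]
Extend elements of $\Z^\Lambda$ by zero outside $\Lambda$, and let $\calE(s):=\sum_{xy}(s_x-s_y)^2$, the sum being over the edges of $\Z^2$.
For $\kappa>0$ and $h\in\R^\Lambda$, let $\nu_{\Lambda,\kappa}^h$ be the probability measure on $\Z^\Lambda$ proportional to $\exp(-\kappa\calE(s)+\langle h,s\rangle)$.
\end{definition}

\subsection{Statement of the main results}

\begin{theorem}[absence of symmetry breaking]\label{thm:symmetry}
For each $R$ there is an $\varepsilon_R>0$ such that, if $\curv(\Phi)\leq\varepsilon_R$, then every Gibbs measure is invariant under $\tau$.
More precisely, for each $r\geq0$ there is a constant $C_r$, depending only on $r$, such that
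\[
\left|\gamma_\Lambda(\tau^{-1}A,\psi)-\gamma_\Lambda(A,\psi)\right|\leq\frac{C_r}{\sqrt{\log L}}
\]
for all $L\geq\max(r,2)$, all finite $\Lambda\supset\Lambda_L$, all admissible $\psi$, and all events $A$ depending only on the spins in $\Lambda_r$.
\end{theorem}

\begin{theorem}[delocalisation]\label{thm:deloc}
Suppose that $\curv(\Phi)\leq\varepsilon_R$ and that $\eta$ is a height.
Then, for all $L\geq2$, all finite $\Lambda\supset\Lambda_L$, and all admissible $\psi$,
\[
\Var_{\gamma_\Lambda(\cdot,\psi)}(\eta)\geq c\log L
\qquad\text{and}\qquad
\sup_{a\in\R}\gamma_\Lambda\big(\eta\in[a,a+1),\psi\big)\leq\frac C{\sqrt{\log L}},
\]
where $c,C>0$ are universal.
In particular, there is no Gibbs measure.
\end{theorem}

We spell out two special cases.

\begin{corollary}[height functions]\label{cor:heights}
Let $E_x=\Z^n$ with the counting measure, and fix a nonzero $v\in\Z^n$.
Let $\Phi_x=\beta V_x$, where $V_x$ depends only on $\phi|_{B_x}$ and is unchanged when $v$ is added at all sites.
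Suppose that one of the following holds for all $x$, $y$, $z$, and $\phi$:
\begin{enumerate}
\item $|V_x(\phi+e_yv)-V_x(\phi)|\leq1$, in which case set $\alpha:=2$;
\item $|V_x(\phi+e_yv+e_zv)-V_x(\phi+e_yv)-V_x(\phi+e_zv)+V_x(\phi)|\leq1$, in which case set $\alpha:=1$.
\end{enumerate}
If $0<\beta\leq\varepsilon_R/2$, then there is no Gibbs measure, and
\[
\Var_{\gamma_\Lambda(\cdot,\psi)}\big(\langle v,\phi_0\rangle/|v|^2\big)\geq c_R\,\beta^{-\alpha}\log L
\]
for all $L\geq2$, all finite $\Lambda\supset\Lambda_L$, and all admissible $\psi$.
Here $c_R>0$ depends only on $R$.
\end{corollary}

Up to a rescaling of $\beta$, this covers every finite-range Lipschitz gradient interaction, whatever the signs of its couplings.
It also covers slabs, with $n$ layers and $v=(1,\dots,1)$, and surfaces of higher codimension.
The discrete Gaussian model shows that the order $\beta^{-1}\log L$ in the second case cannot be improved.

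\begin{corollary}[$\Z_q$-symmetric spin models]\label{cor:clock}
Let $E_x=\R/2\pi\Z$, and let each $\lambda_x$ be a probability measure invariant under rotation by $2\pi/q$.
Let $\Phi_x=\beta V_x$, where $V_x$ depends only on the spins in $B_x$ and is invariant under their simultaneous rotation by $2\pi/q$.
Every Gibbs measure is invariant under this rotation in each of the following cases:
\begin{enumerate}
\item the $V_x$ are $C^2$ with all second partial derivatives bounded by $1$, and $\beta\leq\varepsilon_Rq^2/4\pi^2$;
\item the $V_x$ have a common modulus of continuity $w$ in each variable, and $2\beta w(2\pi/q)\leq\varepsilon_R$.
\end{enumerate}
\end{corollary}

Here $\lambda_x$ may be uniform on $q$ equally spaced angles, or may describe a $q$-fold crystal field of any strength.
The interaction may be frustrated, chiral, or disordered.

All these statements are derived from the following representation.

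\begin{theorem}[the conditional ferromagnet]\label{thm:hidden}
For all $R\geq1$ and $\kappa>0$ there is an $\varepsilon(R,\kappa)>0$ with the following property.
Suppose that $\curv(\Phi)\leq\varepsilon(R,\kappa)$, that $\Lambda$ is finite, and that $\psi$ is admissible for $\Lambda$.
Then there is a random triple $(\sigma,h,s)\in\Omega\times\R^\Lambda\times\Z^\Lambda$ such that:
\begin{enumerate}
\item the law of $\tau^s\sigma$ is $\gamma_\Lambda(\cdot,\psi)$;
\item conditionally on $(\sigma,h)$, the law of $s$ is $\nu_{\Lambda,\kappa}^h$.
\end{enumerate}
\end{theorem}

\section{Background on the discrete Gaussian model}\label{sec:background}

This section concerns only the measures $\nu_{\Lambda,\kappa}^h$.
Its outcome is Lemma~\ref{lem:flat}, which says that they are spread out uniformly in the field $h$.

\subsection{Delocalisation in zero field}

The following theorem is the only place where we use that the dimension is two.

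\begin{theorem}[\cite{FS81}; see also~\cite{KP17,Wir19}]\label{thm:base}
There are $\kappa_0,c_0>0$ such that the variance of $s_0$ under $\nu^0_{\Lambda_L,\kappa_0}$ is at least $c_0\log L$ for all $L\geq2$.
\end{theorem}

It also has a proof by planar percolation, in the line of~\cite{LO24}.
Delocalisation is shown in~\cite{Lam22a,AHPS21}, and the logarithmic rate follows from the dichotomy in~\cite{Lam22b}.
From now on we set
\[
\varepsilon_R:=\varepsilon(R,\kappa_0).
\]

\subsection{Two replicas}

Let $\LL$ be a lattice spanning a finite-dimensional real vector space $U$, and let $Q$ be a positive definite quadratic form on $U$.
We also write $Q$ for the associated symmetric bilinear form.
For $x\in U$ and for a linear form $h$, put
\[
\Theta(x):=\sum_{s\in\LL}e^{-Q(s+x)},\qquad Y(h):=\sum_{s\in\LL}e^{-Q(s)+h(s)}.
\]
The function $\Theta$ is even and $\LL$-periodic.
By Poisson summation its Fourier coefficients are positive, so that
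\begin{equation}\label{eq:max}
\Theta(x)\leq\Theta(0).
\end{equation}
Define $x_h\in U$ by $h=2Q(x_h,\cdot)$.
Completing the square gives
\begin{equation}\label{eq:square}
Y(h)=e^{Q(x_h)}\Theta(x_h),\qquad Q(x_h)=\sup_{z\in U}\big(h(z)-Q(z)\big).
\end{equation}
Let $\Var_h$ denote the variance in the probability measure on $\LL$ proportional to $e^{-Q+h}$.
The next lemma is due to Regev and Stephens-Davidowitz~\cite{RSD17}, and we include its short proof.

\begin{lemma}[a field increases the variance]\label{lem:replica}
We have $\Var_h(f)\geq\Var_0(f)$ for all linear forms $h$ and $f$.
\end{lemma}

\begin{proof}
For a coset $\pi\in\LL/2\LL$, set $\theta_\pi(z):=\sum_{a\in\pi}e^{-Q(a+z)/2}$.
The map $(s,s')\mapsto(s+s',s-s')$ is a bijection from $\LL^2$ to the set of pairs that lie in a common coset.
The parallelogram law therefore yields
\[
\Theta(x)\Theta(y)=\sum_\pi\theta_\pi(x+y)\,\theta_\pi(x-y).
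\]
In particular $\sum_\pi\theta_\pi(z)^2=\Theta(z)\Theta(0)$, and the Cauchy--Schwarz inequality gives
\[
\Theta(x)^2\Theta(y)^2\leq\Theta(0)^2\,\Theta(x+y)\,\Theta(x-y).
\]
Take $x=x_h$ and $y=tx_f$ with $t\in\R$.
By~\eqref{eq:square} and the parallelogram law, the inequality becomes
\[
\frac{Y(h+tf)\,Y(h-tf)}{Y(h)^2}\geq\left(\frac{Y(tf)}{Y(0)}\right)^2.
\]
As $t\to0$, the two sides equal $1+t^2\Var_h(f)+o(t^2)$ and $1+t^2\Var_0(f)+o(t^2)$ respectively.
\end{proof}

\subsection{Log-concavity}

For $0\leq r\leq L$, let $\LL_r$ be the lattice of those $s\in\Z^{\Lambda_L}$ which are constant on $\Lambda_r$.
Write
\[
\nu_{L,r}^h:=\nu_{\Lambda_L,\kappa_0}^h(\,\cdot\,|\,\LL_r).
\]
For $r=0$ the conditioning is trivial.
The following fact is standard; compare~\cite{She05}.

\begin{lemma}[log-concavity]\label{lem:logconcave}
The law $p$ of $s_0$ under $\nu_{L,r}^h$ satisfies $p(a+1)p(a-1)\leq p(a)^2$ for all $a\in\Z$.
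Consequently $p$ is unimodal, and $\max_ap(a)\leq C/\sqrt{\Var(p)}$ for a universal constant $C$.
\end{lemma}

\begin{proof}
Let $s,s'\in\LL_r$ satisfy $s_0=a+1$ and $s_0'=a-1$.
Regard them as functions on $\Z^2$, and define
\[
t:=(s-1)\vee s',\qquad t':=\big((s-1)\wedge s'\big)+1.
\]
Then $t,t'\in\LL_r$, $t_0=t_0'=a$, and $t+t'=s+s'$.
Moreover $\calE(t)+\calE(t')\leq\calE(s)+\calE(s')$, because $\calE$ is submodular and unchanged by the addition of constants.
The four functions theorem~\cite{AD78}, applied to $s-1$ and $s'$ on finite truncations of the lattice, gives $p(a+1)p(a-1)\leq p(a)^2$.

Let $m$ be a mode, and put $p_*:=p(m)$ and $N:=\lceil e/p_*\rceil$.
Unimodality gives $p(m\pm N)\leq1/(N+1)\leq p_*/e$.
Log-concavity then gives $p(m\pm k)\leq p_*e^{-\lfloor k/N\rfloor}$ for all $k\geq0$.
Hence $\Var(p)\leq C'p_*N^3\leq C^2/p_*^2$.
\end{proof}

\subsection{A bound that is uniform in the field}

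\begin{lemma}\label{lem:flat}
For each $r\geq0$ there is a $C_r$ such that
\[
\max_{a\in\Z}\nu_{L,r}^h(s_0=a)\leq\frac{C_r}{\sqrt{\log L}}
\]
for all $L\geq\max(r,2)$ and all $h\in\R^{\Lambda_L}$.
\end{lemma}

\begin{proof}
Let $Q:=\kappa_0\calE$ and $\nu:=\nu^0_{L,0}$.
We first show that $\nu(\LL_r)\geq\delta_r$ for some $\delta_r>0$ that does not depend on $L$.

For an edge $xy$ we have $Q(z)\geq\kappa_0(z_x-z_y)^2$.
Thus~\eqref{eq:max} and~\eqref{eq:square} give $\nu(e^{t(s_x-s_y)})\leq e^{t^2/4\kappa_0}$, and so $\nu((s_x-s_y)^2)\leq1/2\kappa_0$.
By Markov's inequality, with probability at least $1/2$ all increments of $s$ along edges in $\Lambda_r$ are bounded by a constant depending only on $r$.
This event is a union of $N_r$ cosets of $\LL_r$, where $N_r$ depends only on $r$.

No coset $g+\LL_r$ has more mass than $\LL_r$ itself.
Indeed, write $g=g'+g''$, where $g'$ lies in the span of $\LL_r$ and $g''$ is $Q$-orthogonal to it.
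Then~\eqref{eq:max}, applied to the lattice $\LL_r$, gives
\[
\sum_{t\in\LL_r}e^{-Q(t+g)}=e^{-Q(g'')}\sum_{t\in\LL_r}e^{-Q(t+g')}\leq\sum_{t\in\LL_r}e^{-Q(t)}.
\]
We may therefore take $\delta_r:=1/2N_r$.

Theorem~\ref{thm:base} and Lemma~\ref{lem:logconcave} imply that $\nu(s_0=a)\leq C/\sqrt{c_0\log L}$ for every $a$.
It follows that
\[
\max_a\nu^0_{L,r}(s_0=a)\leq u:=\frac C{\delta_r\sqrt{c_0\log L}}.
\]
By enlarging $C_r$ we may assume that $L$ is so large that $u\leq1/4$.
Every interval of length $1/4u$ then has probability at most $1/2$.
The variance of $s_0$ under $\nu^0_{L,r}$ is thus at least $1/128u^2$.
By Lemma~\ref{lem:replica}, applied to $\LL_r$, the same bound holds under $\nu_{L,r}^h$.
A second application of Lemma~\ref{lem:logconcave} completes the proof.
\end{proof}

\section{The conditional ferromagnet}\label{sec:hidden}

In this section we prove Theorem~\ref{thm:hidden}.
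We first decompose a single Boltzmann factor, and then multiply the decompositions together.

\subsection{Mixtures of off-centre Gaussians}

For $F:\Z^n\to\R$, write $\nabla_iF(k):=F(k+e_i)-F(k)$, where $e_1,\dots,e_n$ is the standard basis.

\begin{lemma}[exact Gaussian mixtures]\label{lem:mixture}
For each positive definite quadratic form $Q$ on $\R^n$ there is an $\varepsilon>0$ with the following property.
If $F:\Z^n\to\R$ satisfies $|\nabla_i\nabla_jF|\leq\varepsilon$ for all $i$ and $j$, then
\[
e^{-F(k)}=e^{-Q(k)}\sum_{m\in\Z^n}w_m\,e^{\langle b_m,k\rangle}\qquad\text{for all }k\in\Z^n,
\]
where the weights $w_m>0$ and the vectors $b_m\in\R^n$ are measurable functions of $F$.
\end{lemma}

\begin{proof}
Define the remainder
\[
\rho(k,m):=F(k)-F(m)-\langle\nabla F(m),k-m\rangle.
\]
Follow a shortest lattice path from $m$ to $k$.
Each step changes $F$ by $\pm\nabla_iF(m')$ for some $i$ and some point $m'$ on the path, and $|\nabla_iF(m')-\nabla_iF(m)|\leq\varepsilon|k-m|_1$.
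Therefore
\begin{equation}\label{eq:taylor}
|\rho(k,m)|\leq\varepsilon|k-m|_1^2.
\end{equation}

We look for a bounded positive function $a:\Z^n\to\R$ such that
\begin{equation}\label{eq:ansatz}
e^{-F(k)}=\sum_m a(m)\exp\big(-F(m)-\langle\nabla F(m),k-m\rangle-Q(k-m)\big).
\end{equation}
This suffices, since expanding $Q(k-m)$ puts each term in the required form.
Multiplying by $e^{F(k)}$, we see that~\eqref{eq:ansatz} is the linear equation $(T+P)a=\mathbf 1$ on $\ell^\infty(\Z^n)$, where
\[
Ta(k):=\sum_me^{-Q(k-m)}a(m),\qquad Pa(k):=\sum_me^{-Q(k-m)}\big(e^{\rho(k,m)}-1\big)a(m).
\]

The operator $T$ is convolution with $e^{-Q}$.
The Fourier series $\theta\mapsto\sum_je^{-Q(j)}e^{i\langle j,\theta\rangle}$ is smooth, and by Poisson summation it is strictly positive.
Its reciprocal is therefore smooth and has summable Fourier coefficients.
Convolution with these coefficients is a bounded inverse of $T$ on $\ell^\infty(\Z^n)$, and its norm depends only on $Q$.
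Note that $T^{-1}\mathbf 1=\Sigma^{-1}\mathbf 1$, where $\Sigma:=\sum_je^{-Q(j)}$.

On the other hand,~\eqref{eq:taylor} gives
\[
\|P\|\leq\sum_{j\in\Z^n}e^{-Q(j)}\big(e^{\varepsilon|j|_1^2}-1\big).
\]
The right side does not depend on $F$, and tends to zero with $\varepsilon$ by dominated convergence.
Choose $\varepsilon$ so small that $\|T^{-1}\|\,\|P\|\leq1/3$.
Then
\[
a:=\Sigma^{-1}\sum_{\ell\geq0}(-T^{-1}P)^\ell\,\mathbf 1
\]
solves the equation and satisfies $\|\Sigma a-\mathbf 1\|_\infty\leq1/2$.
In particular $a$ is positive.
The series also shows that each $a(m)$ is a measurable function of $F$.
\end{proof}

\subsection{The proof of the representation}

\begin{proof}[Proof of Theorem~\ref{thm:hidden}]
For $s\in\Z^{B_x}$, define
\[
Q_x(s):=\frac{\kappa}{2R(R+1)}\sum_{yz\subset B_x}(s_y-s_z)^2,
\]
where the sum is over the edges contained in $B_x$.
This is a positive definite quadratic form in the $n=(R+1)^2-1$ coordinates $k_y:=s_y-s_x$ with $y\in B_x\smallsetminus\{x\}$.
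Up to translation it does not depend on $x$.
Let $\varepsilon(R,\kappa)$ be the constant that Lemma~\ref{lem:mixture} provides for this form.

Fix $\sigma\in\Omega$.
Since $\Phi_x\circ\tau=\Phi_x$, the quantity $\Phi_x(\tau^s\sigma)$ is a function of the coordinates $k$.
The second differences of this function are bounded by $\curv(\Phi)$.
Lemma~\ref{lem:mixture} therefore writes $e^{-\Phi_x(\tau^s\sigma)}$ as $e^{-Q_x(s)}$ times a positive combination of exponentials of linear functions of $s$.

Now let $s\in\Z^\Lambda$, and multiply these identities over all $x$ such that $B_x$ meets $\Lambda$.
An edge with an endpoint in $\Lambda$ lies in exactly $R(R+1)$ of the boxes $B_x$, and all of those meet $\Lambda$.
Along every other edge, the increment of $s$ is zero.
Hence the forms $Q_x(s)$ add up to $\frac\kappa2\calE(s)$, and we obtain
\begin{equation}\label{eq:product}
e^{-H_\Lambda(\tau^s\sigma)}=e^{-\frac\kappa2\calE(s)}\sum_{\mathbf m}W_{\mathbf m}(\sigma)\,e^{\langle h_{\mathbf m}(\sigma),s\rangle}.
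\end{equation}
Here $\mathbf m$ ranges over a countable set, and the functions $W_{\mathbf m}>0$ and $h_{\mathbf m}\in\R^\Lambda$ are measurable in $\sigma$ and do not depend on $s$.

Sample $\omega$ from $\gamma_\Lambda(\cdot,\psi)$, sample $s$ independently from $\nu^0_{\Lambda,\kappa/2}$, and put $\sigma:=\tau^{-s}\omega$.
The first assertion of the theorem then holds by construction.
The configuration $\sigma$ equals $\psi$ outside $\Lambda$, and twists preserve $\prod_{x\in\Lambda}\lambda_x$.
With respect to the product of this measure and the counting measure, the pair $(\sigma,s)$ therefore has a density proportional to
\[
e^{-H_\Lambda(\tau^s\sigma)}\,e^{-\frac\kappa2\calE(s)}=\sum_{\mathbf m}W_{\mathbf m}(\sigma)\,e^{-\kappa\calE(s)+\langle h_{\mathbf m}(\sigma),s\rangle},
\]
where we used~\eqref{eq:product}.
Given $(\sigma,s)$, sample an index $\mathbf m$ with probability proportional to the corresponding term of this sum, and set $h:=h_{\mathbf m}(\sigma)$.
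Conditionally on $(\sigma,\mathbf m)$, the law of $s$ is $\nu^h_{\Lambda,\kappa}$.
Since this law depends on $(\sigma,\mathbf m)$ only through $h$, the second assertion follows.
\end{proof}

The independent twist in the last step makes it unnecessary to distinguish between finite and infinite orbits of $\tau$.
For a $\Z_q$ symmetry, it lifts the angles to an integer-valued field.

\section{Delocalisation}\label{sec:deloc}

We turn to Theorem~\ref{thm:deloc} and Corollary~\ref{cor:heights}.
Suppose that $\Lambda\supset\Lambda_L$ and that $\psi$ is admissible for $\Lambda$.
By Fubini's theorem, $\gamma_\Lambda(\cdot,\psi)$ is a mixture of measures $\gamma_{\Lambda_L}(\cdot,\psi')$ with $\psi'$ admissible for $\Lambda_L$.
The bounds in Theorems~\ref{thm:symmetry} and~\ref{thm:deloc} are preserved under taking mixtures.
We may thus assume that $\Lambda=\Lambda_L$, both here and in the next section.

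\begin{proof}[Proof of Theorem~\ref{thm:deloc}]
Let $(\sigma,h,s)$ be the triple of Theorem~\ref{thm:hidden} with $\kappa=\kappa_0$.
The law of $\eta$ under $\gamma_{\Lambda_L}(\cdot,\psi)$ is that of
\[
\eta(\tau^s\sigma)=\eta(\sigma)+s_0.
\]
Condition on $(\sigma,h)$.
The first term is then constant, and $s$ has the law $\nu_{L,0}^h$.
By Lemma~\ref{lem:replica} and Theorem~\ref{thm:base}, the conditional variance of $s_0$ is at least $c_0\log L$.
The law of total variance gives the first bound.

The event $\eta(\sigma)+s_0\in[a,a+1)$ corresponds to a single value of $s_0$.
Its conditional probability is at most $C_0/\sqrt{\log L}$ by Lemma~\ref{lem:flat} with $r=0$, which gives the second bound.

Finally, a Gibbs measure $\mu$ would satisfy $\mu=\mu\gamma_{\Lambda_L}$ for every $L$.
It would then give probability zero to $\{\eta\in[a,a+1)\}$ for every $a\in\Z$, which is impossible.
\end{proof}

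To obtain the right dependence on the temperature, we apply the theorem to the largest shift whose curvature is still small.

\begin{proof}[Proof of Corollary~\ref{cor:heights}]
Let $M\geq1$ be an integer, and let each $\tau_x$ be the addition of $Mv$.
Then $\eta:=\langle v,\phi_0\rangle/M|v|^2$ is a height.

In the first case, a second difference with step $M$ is a difference of two first differences, so that $\curv(\Phi)\leq2\beta M$.
We take $M:=\lfloor\varepsilon_R/2\beta\rfloor$.
In the second case, it is a sum of $M^2$ second differences with step $1$, so that $\curv(\Phi)\leq\beta M^2$.
We take $M:=\lfloor\sqrt{\varepsilon_R/\beta}\rfloor$.

In both cases $M\geq1$, $\curv(\Phi)\leq\varepsilon_R$, and $M^2\geq c_R'\beta^{-\alpha}$.
Theorem~\ref{thm:deloc} excludes Gibbs measures and bounds the variance of $M\eta$ from below by $cM^2\log L$.
\end{proof}

\section{Absence of symmetry breaking}\label{sec:symmetry}

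It remains to prove Theorem~\ref{thm:symmetry} and Corollary~\ref{cor:clock}.
We now need to control the whole configuration in a box.
To do so we condition on the increments of $s$ in that box, which leaves a single integer to be sampled.

\begin{proof}[Proof of Theorem~\ref{thm:symmetry}]
Let $(\sigma,h,s)$ be the triple of Theorem~\ref{thm:hidden} with $\Lambda=\Lambda_L$ and $\kappa=\kappa_0$.
Define $g_x:=s_x-s_0$ for $x\in\Lambda_r$, and $g_x:=0$ elsewhere.
Then $t:=s-g$ belongs to $\LL_r$, and $t_0=s_0$.

Condition on $(\sigma,h,g)$.
The weight of $t\in\LL_r$ is proportional to
\[
\exp\big(-\kappa_0\calE(t+g)+\langle h,t+g\rangle\big).
\]
Expanding the square shows that $t$ has the law $\nu_{L,r}^{h'}$ for some field $h'$ determined by $h$ and $g$.
Let $p$ denote the conditional law of $s_0$.
By Lemmas~\ref{lem:logconcave} and~\ref{lem:flat}, it is unimodal and $\max_ap(a)\leq C_r/\sqrt{\log L}$.

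On $\Lambda_r$, the configuration $\omega:=\tau^s\sigma$ agrees with the result of applying $\tau$ exactly $s_0$ times to $\xi:=\tau^g\sigma$, and $\xi$ is fixed by the conditioning.
The conditional probabilities of $\{\omega\in A\}$ and $\{\tau\omega\in A\}$ are therefore
\[
\sum_{a\in\Z}p(a)\,1_A(\tau^a\xi)\qquad\text{and}\qquad\sum_{a\in\Z}p(a-1)\,1_A(\tau^a\xi).
\]
They differ by at most $\frac12\sum_a|p(a)-p(a-1)|$, which equals $\max_ap(a)$ by unimodality.
Averaging over $(\sigma,h,g)$ proves the displayed bound in the theorem.

If $\mu$ is a Gibbs measure, integrate this bound against $\mu$ and let $L\to\infty$.
This shows that $\mu(\tau^{-1}A)=\mu(A)$ for every event $A$ depending on finitely many spins, and hence for every event.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:clock}]
Let each $\tau_x$ be the rotation by $2\pi/q$.
The curvature is at most $\beta(2\pi/q)^2$ in the first case, and at most $2\beta w(2\pi/q)$ in the second.
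Now apply Theorem~\ref{thm:symmetry}.
\end{proof}

We close with two further applications.
The first is the floating crystal from the introduction, in the case of a fixed network of bonds.
Let $E_x=\R^2$ describe the displacement of an atom.
Let $\lambda_x$ have a density given by a substrate potential of any strength, with period $\ell$ in the first coordinate, and let $\tau_x$ be the translation by this period.
Suppose that $\Phi_x=\beta V_x$, where $V_x$ is invariant under common translations of the atoms and is $C^2$ with second partial derivatives bounded by $1$.
The curvature is then at most $\beta\ell^2$.
If $\beta\ell^2\leq\varepsilon_R$, Theorem~\ref{thm:deloc} shows that the displacement has logarithmically diverging variance for every boundary condition, so the crystal does not lock.

The second concerns other graphs.
Consider any set of vertices in $\R^2$ with a bounded number of points in each unit square, and any finite-range interaction between them.
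Grouping the vertices in each square into a single spin, with a one-point spin space for empty squares, puts the model in the setting of Section~\ref{sec:main}.
Theorems~\ref{thm:symmetry} and~\ref{thm:deloc} therefore hold on such graphs too, whether or not they are planar or periodic.

\end{document}
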